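\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{keylem}{Key Lemma}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tmin}{\tau_{\min}}
\newcommand{\tmax}{\tau_{\max}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\pr}{pr}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1.}}

\begin{document}
\title[H\"older potentials of Sinai billiard flows]
{Every H\"older potential of a finite horizon Sinai billiard flow has a unique equilibrium state}
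\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the flow of a planar dispersing billiard with finite horizon. We show that every H\"older continuous potential is hyperbolic for this flow: its pressure is strictly larger than its maximal ergodic average. We deduce that every such potential has a unique equilibrium state, and that this measure has positive entropy and full support. Nothing is assumed about the size of the potential or the frequency of nearly grazing collisions.
\end{abstract}
\maketitle

\section{Introduction}
For a transitive Anosov flow, each H\"older continuous potential has exactly one equilibrium state~\cite{BR75}. The dispersing billiards of Sinai~\cite{Sin70} are the basic mechanical counterpart of Anosov flows, but grazing collisions make their collision map discontinuous and their flow non-differentiable. The known extensions of the classical theorem to these billiards restrict the table or the potential.

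Baladi and Demers~\cite{BD20} constructed the unique measure of maximal entropy of the collision map~$T$ when its entropy exceeds $s_0\ln 2$, where $s_0$ bounds the frequency of nearly grazing collisions. Climenhaga and Day~\cite{CD26} recently removed this hypothesis. For a piecewise H\"older potential~$g$, the best result we know of is due to Carrand~\cite{Car22}. It gives a unique equilibrium state when
\begin{equation}\tag{$*$}
P_*(T,g)-\sup g>s_0\ln 2
\quad\text{and}\quad
\sup g-\inf g<\ln\Lambda,
\end{equation}
where $P_*$ is the pressure and $\Lambda$ the minimal expansion rate. The second inequality can be replaced by a ``small singular pressure'' condition. Baladi, Carrand and Demers~\cite{BCD24} used this to treat the zero potential of the flow, again under a condition on~$s_0$. See~\cite{BD22} for the geometric potentials, which are unbounded, and~\cite{DL26} for a survey.

Our purpose is to show that for the flow, existence and uniqueness hold for all tables with finite horizon and all H\"older continuous potentials.

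To be precise, let $Q$ be obtained from $\R^2/\Z^2$ by removing the interiors of finitely many disjoint closed convex \emph{scatterers}, whose boundaries are $C^3$ and have positive curvature. We assume that the \emph{horizon is finite}: every straight line meets the interior of a scatterer. Let $\Omega$ be the quotient of $Q\times S^1$ that identifies incoming and outgoing vectors over~$\partial Q$. The billiard flow $(\Phi^t)_{t\in\R}$ is a continuous flow on this compact space. A function $\varphi:\Omega\to\R$ is \emph{$\alpha$-H\"older continuous} if its lift to $Q\times S^1$ is, and $\|\varphi\|_\alpha$ denotes the sum of $\sup|\varphi|$ and the H\"older constant of the lift. For example, $\varphi$ can be any H\"older continuous function of the position. Put
$$
P(\varphi):=\sup_\mu\Big(h_\mu(\Phi^1)+\int\varphi\,d\mu\Big)
\quad\text{and}\quad
\beta(\varphi):=\sup_\mu\int\varphi\,d\mu,
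$$
where $\mu$ runs through the invariant probability measures of the flow. An \emph{equilibrium state} is a measure attaining the first supremum. Following Inoquio-Renteria and Rivera-Letelier~\cite{IRRL12}, we call $\varphi$ \emph{hyperbolic} if $P(\varphi)>\beta(\varphi)$.

\begin{mainthm}
For every Sinai billiard flow with finite horizon and every H\"older continuous potential $\varphi:\Omega\to\R$, the following properties hold.
\begin{enumerate}
\item[1.] The potential $\varphi$ is hyperbolic.
\item[2.] It has exactly one equilibrium state. This measure is ergodic, has positive entropy, and charges every nonempty open set.
\end{enumerate}
\end{mainthm}

In particular, there are no first order phase transitions at any temperature.

\begin{cor}\label{c:C1}
For all H\"older continuous $\varphi,\psi:\Omega\to\R$, the function $t\mapsto P(\varphi+t\psi)$ is continuously differentiable on~$\R$.
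\end{cor}

Under their hypotheses, \cite{BCD24,Car22} also prove that the equilibrium state is Bernoulli and adapted. We do not address these properties.

The proof of the Main Theorem has two parts. One shows that hyperbolicity alone can replace~$(*)$. The other is the following quantitative form of part~1.

\begin{keylem}
For each table with finite horizon and each $\alpha\in(0,1]$ there is $C>0$ such that every $\alpha$-H\"older continuous potential $\varphi$ satisfies
$$P(\varphi)\ge\beta(\varphi)+C^{-1}\exp(-C\|\varphi\|_\alpha).$$
\end{keylem}

The mechanism is that of the Key Lemma of~\cite{IRRL12} for rational maps. One builds a free iterated function system with infinitely many branches. Each branch follows an optimal orbit for a long time and then leaves it, losing only a bounded amount of the Birkhoff sum. The choice of the departure time then produces more entropy than the departures cost. For related results on interval maps and shift spaces, see~\cite{Buz04,LRL14,CC19}. Continuity plays a role here that is similar to its role in Buzzi's theorem on piecewise monotone maps~\cite{Buz04}.

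In~\cite{IRRL12} the branches come from Pesin theory. This is not available to us, since a maximizing measure may live on grazing orbits. We use instead that a grazing collision folds a wave front without tearing it. Accordingly, we replace stable and unstable manifolds by stable and unstable \emph{continua}, as in Kato's theory of continuum-wise expansive maps~\cite{Kat93}. We have neither expansivity nor a distortion bound on dynamical balls, which Bowen's method~\cite{Bow74} would require. However, we prove a distortion bound on \emph{connected} sets, and we show that any unstable continuum can be joined to any stable one.

\begin{rem}
Part~1 fails for the collision map, even for smooth potentials. Take a table containing a segment that is perpendicular to scatterers at both ends, is tangent to three scatterers lying on one side of it, and meets no others. It carries a $T$-orbit of period~$8$ with six grazing collisions. Let $B$ be a small neighborhood of these six points. No other orbit visits $B$ three times in a row, because tilting the tangent line to the middle scatterer puts one of the two neighboring collisions behind it. Let $\psi$ be smooth with values in $[-3,1]$, equal to~$1$ at the six points and to~$-3$ outside~$B$. Its average is $0$ on the periodic orbit, and at most $-1/3$ for every other ergodic measure. Entropies are bounded~\cite{BD20}, so for large~$t$ the periodic orbit carries the only equilibrium state of~$t\psi$.
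\end{rem}

\subsection{Organization}
In \S\ref{s:prelim} we list the known facts that we use and introduce a symbolic model. In \S\ref{s:symbolic} we derive the Main Theorem and Corollary~\ref{c:C1} from the Key Lemma and a gluing property (Proposition~\ref{p:gluing}). The distortion bound is proved in \S\ref{s:continua}. In \S\ref{s:IFS} we prove the Key Lemma, assuming that continua can be joined (Proposition~\ref{p:connecting}). Both postponed propositions are proved in \S\ref{s:connecting}, which depends only on \S\ref{s:prelim} and \S\ref{s:continua}.

\section{Preliminaries}\label{s:prelim}
Time reversal $(q,v)\mapsto(q,-v)$ conjugates $\Phi^t$ to $\Phi^{-t}$. So each statement on unstable objects has a stable counterpart, and conversely; we use both. Fix a distance $d$ on $\Omega$ that induces its topology and is invariant under time reversal. Let $\tmin>0$ be the least distance between two scatterers of the table lifted to~$\R^2$, and let $\tmax<\infty$ bound the length of straight segments in~$Q$.

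\subsection{The collision map}\label{ss:map}
Our general reference is~\cite{CM06}. Let $M\subset\Omega$ be the set of collisions, with the usual coordinates $(r,\vartheta)\in\partial Q\times[-\pi/2,\pi/2]$, and let $T:M\to M$ be the collision map. Put
$$\cS_0:=\{|\vartheta|=\pi/2\}\quad\text{and}\quad\cS_{\pm n}:=\bigcup_{i=0}^nT^{\mp i}\cS_0 .$$
A point is \emph{regular} if it lies in none of these sets. Regular points are dense. The map $(p,s)\mapsto\Phi^sp$ is a homeomorphism from $(M\setminus\cS_0)\times(-\tmin/2,\tmin/2)$ onto an open subset of $\Omega$, on which we define $\pr(\Phi^sp):=p$.

\emph{Unstable curves} have slopes in a fixed compact subset of $(0,\infty)$, and \emph{stable curves} in a fixed compact subset of $(-\infty,0)$. For $n\ge1$ the set $\cS_n$ is the union of $\cS_0$ and finitely many compact stable curves. A \emph{stable manifold} is a stable curve on which all positive iterates of $T$ are smooth and contract exponentially. The flow orbits of any two of its points are forward asymptotic, after a time shift.

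Let $\cA$ be the finite set of connected components of $M\setminus(\cS_{-1}\cup\cS_1)$. For a word $w=w_0\cdots w_{n-1}$ in this alphabet, of length $|w|=n$, consider the open sets
$$M_w:=\bigcap_{i=0}^{n-1}T^{-i}w_i\quad\text{and}\quad M^w:=T^{n-1}M_w .$$
Let $\cL$ be the set of words with $M_w\neq\emptyset$, and $\cL_n$ the set of those of length~$n$. We use the following facts.

\begin{enumerate}
\item[(B1)] Each $M_w$, and hence each $M^w$, is connected \cite[Lemma~3.3]{BD20}.

\item[(B2)] There are $C>0$ and $\Lambda>1$ such that $\diam T^nM_w\le C\Lambda^{-n}$ for all $w\in\cL_{2n+1}$. This is uniform hyperbolicity; see \cite[\S3]{BD20}.

\item[(B3)] There is $K$ such that each point of $M$ lies in the closure of at most $Kn$ of the sets $M_w$ with $w\in\cL_n$, and likewise for the sets $M^w$. This is Bunimovich's complexity bound; see \cite[Lemma~5.2]{Che01}.

\item[(B4)] The map $T$ and the flow are mixing for their smooth invariant measures \cite[Chapter~6]{CM06}.

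\item[(B5)] Let $N\subset M$ have zero area, let $A>0$, and let $y\notin\bigcup_{n\ge0}\cS_n$. For all small $\ell>0$ there is an unstable curve $W$ of length $\ell$ centered at $y$ with the following property. Each component of $W\setminus\{y\}$ contains a point whose stable manifold extends a length $A\ell$ to both sides and is not contained in~$N$.

Indeed, by Sinai's Fundamental Theorem \cite[Theorem~5.70]{CM06}, the points with such long stable manifolds fill a proportion of $W$ that tends to~$1$ as $\ell\to0$. By absolute continuity \cite[Theorem~5.42]{CM06} and Fubini's theorem, almost none of these manifolds lies in~$N$.

\item[(B6)] If $W^u$ is an arc of an unstable manifold and $W^s$ is an arc of a stable manifold, then there are $n\ge1$ and an interior point $p\notin\cS_n$ of $W^u$ such that $T^np$ is an interior point of~$W^s$. This is the standard crossing property obtained from mixing and \cite[Lemma~7.87]{CM06}; see the proof of \cite[Proposition~5.5]{BD20}.
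\end{enumerate}

A shortest segment between two scatterers of the lifted table is perpendicular to both and touches no other. It gives a regular hyperbolic periodic point of~$T$, which we denote by~$z$.

\subsection{The symbolic model}
Let $X\subset\cA^{\Z}$ be the subshift with language $\cL$, and $\sigma$ the shift map. The itineraries of regular points are dense in~$X$. By (B2), the formula
$$\{\pi(\xi)\}=\bigcap_{n\ge0}\overline{T^nM_{\xi_{-n}\cdots\xi_n}}$$
defines a H\"older continuous map $\pi:X\to M$. Up to translation, the letter $\xi_0$ determines the two scatterers in $\R^2$ between which the next flight takes place. Let $\tau(\xi)\in[\tmin,\tmax]$ be the distance between the base points of $\pi(\xi)$ and $\pi(\sigma\xi)$ on them. Then $\tau$ is H\"older continuous. By density and continuity, $\Phi^{\tau(\xi)}\pi(\xi)=\pi(\sigma\xi)$, and the orbit between these two points is a straight segment. This segment may graze other scatterers.

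Let $\widehat X$ be the suspension of $\sigma$ with roof~$\tau$. The map $\Pi(\xi,s):=\Phi^s\pi(\xi)$ is continuous and intertwines the two flows. It is onto, since its image is compact and dense. A point of $\Pi^{-1}(x)$ is a \emph{lift} of~$x$. Its \emph{itinerary} on a time interval is the word formed by the letters $\xi_0$ of the successive points $(\xi,0)$ that it visits in that interval.

\begin{lem}\label{l:model}
The following properties hold.
\begin{enumerate}
\item[1.] The map $\Pi_*$ sends the invariant probability measures of $\widehat X$ onto those of $\Omega$, and it preserves entropy.
\item[2.] For each $\eta>0$ there are $\eps,C>0$ with the following property. If $Y\subset\Omega$ satisfies $\diam\Phi^tY\le\eps$ for all $t\in[a,b]$, then the lifts of the points of $Y$ have at most $Ce^{\eta(b-a)}$ itineraries on $(a,b]$.
\end{enumerate}
\end{lem}

\begin{proof}
For $w\in\cL_n$ let $\Omega_w$ be the compact set of all $\Phi^s\pi(\xi)$ with $\xi_0\cdots\xi_{n-1}=w$ and $0\le s\le\tau(\xi)$. If $x\in\Omega_w$, then $\Phi^{-s}x\in\overline{M_w}$ for some $s\in[0,\tmax]$. There are at most $1+\tmax/\tmin$ values of $s$ in this interval with $\Phi^{-s}x\in M$. By (B3), $x$ thus lies in at most $K'n$ of the sets $\Omega_w$, for a constant~$K'$.

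For a lift $(\xi,s)$ of a given point, $s$ and $\xi_0\cdots\xi_{n-1}$ determine the times of the next $n$ visits to the base. So every fiber of $\Pi$ has zero topological entropy, and $\Pi_*$ preserves entropy by the Ledrappier--Walters formula~\cite{LW77}. Surjectivity of $\Pi_*$ holds for every factor map between compact flows. This proves part~1.

Given $n\ge2$, by compactness there is $\eps>0$ such that a set of diameter at most $\eps$ meets at most $K'n$ of the sets $\Omega_w$ with $w\in\cL_n$. Divide $(a,b]$ into intervals of length at most $h:=(n-1)\tmin$. If a lift is at $(\xi,s)$, with $0\le s<\tau(\xi)$, at the start of one of them, then its itinerary there is $\xi_1\cdots\xi_i$ for some $0\le i<n$. Hence there are at most $(K'n^2)^{1+(b-a)/h}$ itineraries on $(a,b]$. Taking $n$ large gives part~2.
\end{proof}

\subsection{Continua}\label{ss:continua}
A \emph{continuum} is a nonempty compact connected set. It is \emph{nondegenerate} if it is not a point. The continua in a compact metric space form a compact space for the Hausdorff distance. If $y$ is a point of a continuum $Y$, there is a continuous path from $\{y\}$ to $Y$ made of subcontinua of $Y$ that contain~$y$. Such a path is called an \emph{order arc}; see \cite{Nad78}.

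Let $F$ be a continuous map from a continuum $Y$ to a metric space. If $Y$ is the union of arbitrary sets $Y_1,\dots,Y_n$, then
\begin{equation}\label{e:chain}
\diam F(Y)\le\sum_{i=1}^n\diam F(Y_i).
\end{equation}
For real valued $F$ this holds because $F(Y)$ is an interval. The general case follows by composing $F$ with the distance to a point.

\section{Hyperbolic potentials of the symbolic model}\label{s:symbolic}
In this section we prove the following proposition, and then deduce the Main Theorem from the Key Lemma. For background on pressure, see~\cite{Wal82}.

\begin{prop}\label{p:uniqueness}
Let $g:X\to\R$ be H\"older continuous and such that $\sup_\nu\int g\,d\nu<P(\sigma,g)$, where $\nu$ runs through the invariant probability measures. Then $g$ has a unique equilibrium state, and its support is~$X$.
\end{prop}

We use the following gluing property, whose proof is given in \S\ref{ss:gluing}.

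\begin{prop}\label{p:gluing}
For each $\rho>0$ and $a\in\cL$ there is $N\ge1$ with the following property. If $v,w\in\cL$ have length at least $N$ and satisfy $\diam M^v\ge\rho$ and $\diam M_w\ge\rho$, then $vuw\in\cL$ for some word $u$ of length at most $N$ that contains~$a$.
\end{prop}

Steps 1 and 2 below are weighted versions of the growth and supermultiplicativity estimates of~\cite{BD20}. Step~3 uses an inequality from~\cite{Bow74}. The idea of joining typical words at a variable position appears in Pavlov's work~\cite{Pav19}.

\begin{proof}[Proof of Proposition~\ref{p:uniqueness}]
Subtracting a constant, assume $P(\sigma,g)=0$. For $w\in\cL_n$ let $e(w)$ be the supremum of $\exp(g+\dots+g\circ\sigma^{n-1})$ on the cylinder $[w]$. Since $g$ is H\"older continuous, there is $C$ such that for $vw\in\cL$,
\begin{equation}\label{e:weights}
C^{-1}e(v)e(w)\le e(vw)\le e(v)e(w).
\end{equation}
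Write $e(\cD):=\sum_{w\in\cD}e(w)$, $Z_n:=e(\cL_n)$ and $Z_n^*:=\max_{k\le n}Z_k$. Then $Z_n\ge1$ and $\frac1n\ln Z_n^*\to0$.

\step{Step 1} \emph{Gluing sets of words.}
By hypothesis $\max_{\cL_m}e$ decays exponentially with~$m$; see \cite[Proposition~3.1]{IRRL12}. Fix $m$ with $K(m+1)\max_{\cL_m}e\le1/2$. By (B3) there is $\rho>0$ such that a set of diameter less than $\rho$ meets at most $K(m+1)$ of the sets $M_w$ with $w\in\cL_{m+1}$, and at most as many of the sets~$M^w$.

If $\diam M^v<\rho$, then $v$ has at most $K(m+1)$ extensions by $m$ letters to the right, so their total weight is at most $e(v)/2$. Let $n>jm$, and consider the words in $\cL_n$ whose prefixes $v$ of lengths $n-m,\dots,n-jm$ all satisfy $\diam M^v<\rho$. By induction on $j$, their total weight is at most $2^{-j}Z_n^*$. The same holds for suffixes $w$ and the sets~$M_w$.

Fix $j\ge1$ and $a\in\cL$, let $N$ be given by Proposition~\ref{p:gluing}, and put $N':=N+2jm$. For $n,n'\ge N'$, $\cD\subset\cL_n$ and $\cD'\subset\cL_{n'}$, let $\cD*\cD'$ be the set of words $vuw\in\cL$ such that:
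\begin{itemize}
\item $v$ is a word of $\cD$ with at most $jm$ final letters deleted;
\item $w$ is a word of $\cD'$ with at most $jm$ initial letters deleted;
\item $u$ contains $a$, and $|u|\le N$.
\end{itemize}
Their lengths differ from $n+n'$ by at most~$N'$. We claim that there is $c=c(j,a)>0$ such that
\begin{equation}\label{e:product}
e(\cD*\cD')\ge c\,e(\cD)e(\cD')
\quad\text{if } e(\cD)\ge2^{1-j}Z_n^*\text{ and }e(\cD')\ge2^{1-j}Z_{n'}^* .
\end{equation}
Indeed, after discarding at most half of the weight of each set, every remaining pair of words can be shortened and then glued by Proposition~\ref{p:gluing}. The resulting map from pairs to $\cD*\cD'$ is at most $(\#\cA)^{2jm}$-to-one. By \eqref{e:weights} it changes weights by a bounded factor.

\step{Step 2} \emph{The number $Z:=\sup_nZ_n$ is finite.}
Suppose not. Apply \eqref{e:product} with $j=1$ and $\cD=\cD'=\cL_k$, where $k\le n$ satisfies $Z_k=Z_n^*$. We get $c_1>0$ such that $c_1Z^*_{2n+N'}\ge(c_1Z_n^*)^2$ for all large~$n$. Choose a large $n_0$ with $c_1Z_{n_0}^*\ge2$, and put $n_{i+1}:=2n_i+N'$. Then $c_1Z^*_{n_i}\ge2^{2^i}$, while $n_i\le2^i(n_0+N')$. This contradicts $\frac1n\ln Z_n^*\to0$.

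\step{Step 3} \emph{Conclusion.}
Equilibrium states exist because $\sigma$ is expansive. Let $\nu$ be one, and let $\cD\subset\cL_n$ be such that the union of its cylinders has measure $p\ge1/2$. By concavity of the logarithm,
$$0=n\Big(h_\nu(\sigma)+\int g\,d\nu\Big)\le\sum_{w\in\cL_n}\nu[w]\ln\frac{e(w)}{\nu[w]}\le p\ln e(\cD)+\ln(2Z).$$
So $e(\cD)\ge(2Z)^{-2}$. Fix $j$ with $2^{1-j}Z\le(2Z)^{-2}$.

Suppose that for each large $n$ we are given $\cD_n,\cD_n'\subset\cL_n$, each of measure at least $1/2$ for some equilibrium state. For $J\ge2$ and large $n$, each of the sets
\begin{equation}\label{e:sets}
\cD_{in}*\cD'_{(J-i)n},\qquad 1\le i<J,
\end{equation}
has weight at least $c(2Z)^{-4}$, by \eqref{e:product}. Their union has weight at most $(2N'+1)Z$. So if $J$ is fixed large enough, they are not pairwise disjoint.

If uniqueness fails, there are ergodic equilibrium states $\nu,\nu'$ and a word $b$ with $\nu[b]\neq\nu'[b]$. By the ergodic theorem we can choose $\cD_n$ and $\cD'_n$ so that their words contain $b$ respectively $n\nu[b]+o(n)$ and $n\nu'[b]+o(n)$ times. A word in the $i$-th set of \eqref{e:sets} then contains $b$ exactly $n(i\nu[b]+(J-i)\nu'[b])+o(n)$ times. So these sets are disjoint for large $n$, a contradiction.

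Finally, suppose that the equilibrium state gives zero measure to $[a]$ for some $a\in\cL$. Use this word in Step~1, and let $\cD_n=\cD_n'$ consist of the words in $\cL_n$ that do not contain~$a$. A word in the $i$-th set of \eqref{e:sets} contains $a$, but only within a bounded distance of position~$in$. Again the sets are disjoint for large $n$, a contradiction.
\end{proof}

\begin{proof}[Proof of the Main Theorem assuming the Key Lemma]
Part~1 is contained in the Key Lemma. For part~2, consider the H\"older continuous function
$$g(\xi):=\int_0^{\tau(\xi)}\big(\varphi(\Phi^s\pi(\xi))-P(\varphi)\big)\,ds .$$
Given an invariant probability measure $\nu$ on $X$, let $\mu$ be the image under $\Pi$ of its normalized suspension. By Lemma~\ref{l:model} every invariant probability measure of the flow arises in this way, and by Abramov's formula
$$h_\nu(\sigma)=h_\mu(\Phi^1)\int\tau\,d\nu,\qquad
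\int g\,d\nu=\Big(\int\varphi\,d\mu-P(\varphi)\Big)\int\tau\,d\nu .$$
Hence $P(\sigma,g)=0$, and $\mu$ is an equilibrium state of $\varphi$ if and only if $\nu$ is one of~$g$. By part~1,
$$\sup_\nu\int g\,d\nu\le-\tmin(P(\varphi)-\beta(\varphi))<0 .$$
So by Proposition~\ref{p:uniqueness} the potential $\varphi$ has a unique equilibrium state, and it has full support. It is ergodic by uniqueness, and its entropy is at least $P(\varphi)-\beta(\varphi)>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:C1}]
Entropy is upper semicontinuous for $\sigma$. By the correspondence above and compactness, the same holds for the flow. So the unique equilibrium state $\mu_t$ of $\varphi+t\psi$ depends continuously on~$t$. The convex function $t\mapsto P(\varphi+t\psi)$ thus has the continuous subgradient $\int\psi\,d\mu_t$, and is of class~$C^1$.
\end{proof}

\section{Stable and unstable continua}\label{s:continua}
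A continuum $U\subset\Omega$ is \emph{unstable} if $\diam\Phi^{-t}U\to0$ as $t\to+\infty$. In this case we put
$$\size(U):=\sup_{t\ge0}\diam\Phi^{-t}U .$$
\emph{Stable} continua and their size are defined by reversing time. From now on we fix $\alpha\in(0,1]$.

\begin{prop}\label{p:distortion}
For every small $\eps>0$ there are $D>0$ and a nonincreasing function $\omega$ tending to $0$ at $+\infty$ with the following properties. For every unstable continuum $U$ of size at most $\eps$ and every $t\ge0$:
\begin{enumerate}
\item[1.] $\diam\Phi^{-t}U\le\omega(t)$;
\item[2.] for every $\alpha$-H\"older continuous $\varphi$ and all $x,y\in U$,
$$\Big|\int_{-t}^0\varphi(\Phi^sx)\,ds-\int_{-t}^0\varphi(\Phi^sy)\,ds\Big|\le D\|\varphi\|_\alpha .$$
\end{enumerate}
\end{prop}

\begin{proof}
Put $\theta:=\Lambda^{-2/\tmax}$ and choose $\eta>0$ with $\kappa:=e^{4\eta}\theta^\alpha<1$. By compactness there is $d_0\in(0,1/2)$ such that each orbit segment of length~$1$ has a point at distance at least $d_0$ from~$\partial Q$. Let $\eps$ be small enough for part~2 of Lemma~\ref{l:model}, and such that $\eps$-close points of $\Omega$ have $d_0/4$-close positions. The constants $C$ below do not depend on $U$, $\varphi$ or~$j$.

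Fix $x\in U$. For each $j\ge0$ choose $t_j\in[-2j-1,-2j]$ such that the position $q_j$ of $\Phi^{t_j}x$ is at distance at least $d_0$ from~$\partial Q$. For $y\in U$ write $\Phi^{t_j}y=(q,v)$, and put
$$s_j(y):=\langle q_j-q,v\rangle,\qquad G_j(y):=\Phi^{t_j+s_j(y)}y=(q+s_j(y)v,v).$$
Thus $G_j(y)$ is the point where the flight through $(q,v)$ passes closest to~$q_j$. We regard it as a point of $Q\times S^1$. Note that $|s_j|\le d_0/4$ and $s_j(x)=0$. Put
$$F_j(y):=\int_{t_{j+1}+s_{j+1}(y)}^{t_j+s_j(y)}\varphi(\Phi^sy)\,ds .$$
Since the flow and $\varphi$ are continuous, $G_j$ and $F_j$ are continuous on~$U$. We claim that
\begin{equation}\label{e:oscillation}
\diam G_j(U)\le C\kappa^j\quad\text{and}\quad\diam F_j(U)\le C\|\varphi\|_\alpha\kappa^j .
\end{equation}

It is enough to consider large~$j$. Choose a lift of each point of~$U$. Classify the points of $U$ by the itineraries of their lifts on the three intervals
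$$(t_{j+1}-2j,t_{j+1}],\qquad(t_{j+1},t_j],\qquad(t_j,t_j+2j],$$
and by the heights of the lifts above the base at times $t_{j+1}$ and $t_j$, rounded down to multiples of~$1/4$. The three intervals lie in $(-\infty,0]$, so by Lemma~\ref{l:model} there are at most $Ce^{4\eta j}$ classes.

Let $y,y'$ be in the same class. Consider the collisions recorded by their lifts, from the last one before $t_{j+1}$ to the first one after~$t_j$. There are boundedly many. Around each of them, the two symbolic sequences agree for at least $2j/\tmax-2$ letters on both sides. By (B2), corresponding flights have initial points, directions and lengths that differ by at most $C\theta^j$. The condition on heights ensures that, when these flights are lifted side by side to $\R^2$, the same lifts of $q_j$ and of $q_{j+1}$ are used for $y$ and for~$y'$. So the values of $G_j$, and those of $G_{j+1}$, at $y$ and $y'$ differ by at most $C\theta^j$. Comparing the integrals flight by flight gives $|F_j(y)-F_j(y')|\le C\|\varphi\|_\alpha\theta^{\alpha j}$. Since $U$ is connected, \eqref{e:chain} now yields \eqref{e:oscillation}.

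Summing \eqref{e:oscillation} over $j$ gives part~2, since the parts of $[-t,0]$ left over at the two ends have bounded length. For part~1 take $\varphi\equiv1$. Then $F_j(y)-F_j(x)=s_j(y)-s_{j+1}(y)$. As $U$ is unstable we have $s_j(y)\to0$, so \eqref{e:oscillation} gives $|s_j(y)|\le C\kappa^j$. Thus $\Phi^{t_j}U$ has diameter at most $C\kappa^j$ in $Q\times S^1$. Part~1 follows by uniform continuity of the flow on bounded time intervals.
\end{proof}

We fix such an~$\eps$. We take it so small that each point whose backward orbit stays within $\eps$ of that of the periodic point~$z$ is sent by $\pr$ into the local unstable manifold of~$z$, and likewise in forward time. A stable or unstable continuum is \emph{full} if its size equals~$\eps$.

\begin{lem}\label{l:full}
The following properties hold.
\begin{enumerate}
\item[1.] The family of full unstable continua is compact, and there is $c_0>0$ such that each of them has diameter at least $2c_0$.
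\item[2.] If $U$ is a nondegenerate unstable continuum, then $\size(\Phi^tU)$ is nondecreasing in $t$ and exceeds $\eps$ for large~$t$.
\item[3.] If $U$ is unstable and $\size(U)\ge\eps$, then each point of $U$ lies in a full unstable subcontinuum of~$U$.
\end{enumerate}
\end{lem}

\begin{proof}
By Proposition~\ref{p:distortion} the unstable continua of size at most $\eps$ form a closed family. On it, the size is the uniform limit of the continuous functions $\max_{0\le t\le n}\diam\Phi^{-t}(\cdot)$. Since points have size zero, part~1 follows. In part~2 monotonicity is clear, and $\size(\Phi^tU)\le\eps$ implies $\diam U\le\omega(t)$, which fails for large~$t$. The size is also continuous on the subcontinua of a given unstable continuum, so an order arc gives part~3.
\end{proof}

\section{Iterated function systems of continua}\label{s:IFS}
In this section we prove the Key Lemma assuming the following proposition, which is proved in \S\ref{ss:proof connecting}.

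\begin{prop}\label{p:connecting}
The following properties hold.
\begin{enumerate}
\item[1.] Each point of $\Omega$ lies in a full unstable continuum and in a full stable continuum.
\item[2.] Let $U$ be an unstable and $V$ a stable continuum, both nondegenerate, and let $O\subset\Omega$ be open and nonempty. Let $U_k\to U$ and $V_k\to V$ be arbitrary continua. Then there is $t_*$ such that, for infinitely many~$k$, some orbit segment of length at most $t_*$ starts in $U_k$, meets $O$ and ends in~$V_k$.
\end{enumerate}
\end{prop}

By part~2 and the compactness given by Lemma~\ref{l:full}, we can fix $t_*$ such that every full unstable continuum is joined to every full stable continuum by an orbit segment of length at most~$t_*$. We also fix $m\ge1$ with $\omega(m)\le c_0/4$, and put $C_1:=2D+t_*+m$. These constants depend only on the table and on~$\alpha$.

\subsection{The branches}
The next lemma replaces \cite[Proposition~5.1]{IRRL12}. Its part~1 is the bounded loss, and its part~2 is the freeness of the system.

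\begin{lem}\label{l:branches}
Let $\varphi$ be $\alpha$-H\"older continuous with $\beta(\varphi)=0$, and let $U$ be a full unstable continuum. Then there are $t\in[0,t_*]$ and subcontinua $(U_\ell)_{\ell\ge1}$ of $U$ such that, putting $m_\ell:=t+(\ell+1)m$, each $\Phi^{m_\ell}U_\ell$ is a full unstable continuum, and:
\begin{enumerate}
\item[1.] for $p\in U_\ell$ we have $\int_0^{m_\ell}\varphi(\Phi^sp)\,ds\ge-C_1\|\varphi\|_\alpha$;
\item[2.] for $\ell<\ell'$, $p\in U_\ell$ and $p'\in U_{\ell'}$, there is $s\in[0,m_\ell]$ such that $d(\Phi^sp,\Phi^sp')\ge c_0/2$.
\end{enumerate}
\end{lem}

\begin{proof}
There is a point $x_*$ with $\int_0^r\varphi(\Phi^sx_*)\,ds\ge0$ for all $r\ge0$; compare~\cite{Per88}. Otherwise, by compactness, there would be $c,R>0$ such that every orbit has integral at most $-c$ over some initial interval of length at most~$R$. This would give $\beta(\varphi)\le-c/R$.

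Let $V$ be a full stable continuum containing~$x_*$. Choose $t\in[0,t_*]$ and $y\in\Phi^tU\cap V$. By Lemma~\ref{l:full}, for each $\ell\ge1$ we can choose successively:
\begin{itemize}
\item a full unstable continuum $A_\ell\subset\Phi^{t+\ell m}U$ containing $\Phi^{\ell m}y$;
\item a point $a_\ell\in A_\ell$ with $d(a_\ell,\Phi^{\ell m}y)\ge c_0$;
\item a full unstable continuum $B_\ell\subset\Phi^mA_\ell$ containing $\Phi^ma_\ell$.
\end{itemize}
Put $U_\ell:=\Phi^{-m_\ell}B_\ell$, and let $p\in U_\ell$. Applying Proposition~\ref{p:distortion} to $A_\ell$ and then to $V$, we obtain
$$\int_t^{t+\ell m}\varphi(\Phi^sp)\,ds\ge\int_0^{\ell m}\varphi(\Phi^sx_*)\,ds-2D\|\varphi\|_\alpha\ge-2D\|\varphi\|_\alpha .$$
The rest of $[0,m_\ell]$ has length at most $t_*+m$, so part~1 follows.

For part~2 take $s=t+\ell m$. The points $\Phi^sp$ and $a_\ell$ lie in $\Phi^{-m}B_\ell$. The points $\Phi^sp'$ and $\Phi^{\ell m}y$ lie in $\Phi^{-(\ell'-\ell)m}A_{\ell'}$. Both sets have diameter at most $\omega(m)\le c_0/4$, so $d(\Phi^sp,\Phi^sp')\ge c_0/2$.
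\end{proof}

\subsection{Proof of the Key Lemma assuming Proposition~\ref{p:connecting}}
Subtracting $\beta(\varphi)$ from $\varphi$ at most doubles its norm, so we assume $\beta(\varphi)=0$. Each branch has weight at least $\exp(-C_1\|\varphi\|_\alpha)$, so, as in~\cite{IRRL12}, the series of the weights diverges. To get an explicit bound we truncate this series at
$$L:=\big\lceil2\exp(C_1\|\varphi\|_\alpha)\big\rceil,\quad\text{and put}\quad R:=t_*+(L+1)m .$$

Apply Lemma~\ref{l:branches} to a full unstable continuum $U$, then to each of the continua $\Phi^{m_\ell}U_\ell$, and so on. For each word $\underline\ell\in\{1,\dots,L\}^k$ we obtain a point $p_{\underline\ell}\in U$ that follows the corresponding branches during a total time $m_{\underline\ell}\in[k,Rk]$. It satisfies
$$\int_0^{m_{\underline\ell}}\varphi(\Phi^sp_{\underline\ell})\,ds\ge-kC_1\|\varphi\|_\alpha .$$
For two distinct words, apply part~2 of the lemma at the first letter where they differ. It shows that the two orbits are $c_0/2$ apart at some time that precedes both total times.

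There is an integer $n_k\in[k,Rk+1]$ such that $m_{\underline\ell}\in(n_k-1,n_k]$ for at least $L^k/(Rk+1)$ words. The corresponding points form an $(n_k,c_0/3)$-separated set $E_k$ for the flow, and
$$\sum_{p\in E_k}\exp\int_0^{n_k}\varphi(\Phi^sp)\,ds\ge\frac{2^k\exp(-\|\varphi\|_\alpha)}{Rk+1}.$$
Letting $k\to\infty$, the variational principle gives $P(\varphi)\ge(\ln2)/R$. By the definition of $R$, this proves the Key Lemma. \qed

\section{Connecting continua}\label{s:connecting}
It remains to prove Propositions~\ref{p:connecting} and~\ref{p:gluing}. An unstable continuum may be folded at every scale, so the usual crossing lemmas do not apply to it. We first show that it contains a dense orbit. Along this orbit we then move the problem to the periodic point~$z$, where full continua are arcs.

\subsection{Dense orbits in unstable continua}

\begin{lem}\label{l:meets}
Let $N\subset M$ have zero area and let $Y\subset M\setminus\cS_0$ be a nondegenerate continuum. Then $Y$ meets a stable or an unstable manifold that is not contained in~$N$.
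\end{lem}

\begin{proof}
Near a point $y$ we use the coordinates $a=r+\vartheta$ and $b=r-\vartheta$, translated so that $y$ is the origin. Stable curves are graphs $a=f(b)$ and unstable curves are graphs $b=h(a)$, with a uniform Lipschitz constant $\lambda<1$.

\step{Case 1} \emph{$Y$ contains a regular point $y$.}
Apply (B5) and its time reversal, with $A$ large and $\ell$ small. We get stable manifolds $a=f_\pm(b)$ and unstable manifolds $b=h_\pm(a)$, none contained in $N$, such that
$$0<\pm f_\pm(0)\le4\ell\quad\text{and}\quad0<\pm h_\pm(0)\le4\ell .$$
For $A$ large, the four functions are defined on $[-R\ell,R\ell]$, where $R:=5/(1-\lambda)$. In the square $\max(|a|,|b|)<R\ell$, the inequalities
$$f_-(b)<a<f_+(b),\qquad h_-(a)<b<h_+(a)$$
define an open neighborhood of $y$ on which $\max(|a|,|b|)\le4\ell/(1-\lambda)$. Its boundary is therefore contained in the four manifolds. For small $\ell$ the continuum $Y$ is not contained in this neighborhood, so it meets the boundary.

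\step{Case 2} \emph{$Y$ contains no regular point.}
Then $Y$ is covered by countably many compact stable and unstable curves. By Baire's theorem one of them contains a nonempty relatively open subset of $Y$, and hence a nondegenerate subcontinuum. So $Y$ contains an arc $\gamma$, which by symmetry we assume to be an unstable curve. As $\gamma$ is transverse to stable curves, it has an interior point $y\notin\bigcup_{n\ge0}\cS_n$. Write $\gamma$ as $b=h(a)$, and let $f_+$ be given by (B5) at $y$ as in Case~1. For small $\ell$, the map $f_+\circ h$ is a contraction of $[-R\ell,R\ell]$ into itself. Its fixed point gives a point of $\gamma$ on a stable manifold not contained in~$N$.
\end{proof}

For $0<|s|<\tmin$ the map $\Phi^s$ has no fixed point, so $\inf_xd(x,\Phi^sx)>0$. It follows that $\pr$ is injective on every stable or unstable continuum contained in its domain.

\begin{lem}\label{l:dense}
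Every nondegenerate unstable continuum $U$ contains a point whose forward orbit accumulates on all of~$\Omega$.
\end{lem}

\begin{proof}
Every forward orbit has a collision that is not grazing. Replacing $U$ by a small subcontinuum of a forward image, we can thus assume that $U$ lies in the domain of~$\pr$. Then $Y:=\pr(U)$ is a nondegenerate continuum in $M\setminus\cS_0$.

Fix $x\in U$, and let $E$ be the set of those $y\in\Omega$ for which there is $s\in\R$ with $d(\Phi^{-t}y,\Phi^{s-t}x)\to0$ as $t\to+\infty$. For each $\delta>0$, the set $E$ is covered by the countably many sets
$$\{y:d(\Phi^{-t}y,\Phi^{s-t}x)\le\delta\text{ for all }t\ge n\},\qquad s\in\mathbb Q,\ n\ge1 .$$
For small $\delta$ these have zero volume. Indeed, by mixing, the backward images of a set of positive volume eventually meet each of two given open sets. As $E$ is invariant under the flow, $E\cap M$ has zero area.

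Let $N$ be the union of $E\cap M$ and the set of points of $M$ whose forward orbit does not accumulate on all of~$\Omega$. By (B4), $N$ has zero area. Since $Y\subset E$, each unstable manifold that meets $Y$ is contained in~$N$. So by Lemma~\ref{l:meets}, $Y$ meets a stable manifold that has a point outside~$N$. All points of this manifold have the same forward limit set, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{p:connecting}}\label{ss:proof connecting}
Let $U$ be an arc of the local strong unstable manifold of $z$ for the flow. By Lemma~\ref{l:full}, the union of all full unstable continua is closed and contains $\Phi^tU$ for all large~$t$. By Lemma~\ref{l:dense} it equals~$\Omega$. Together with time reversal, this proves part~1.

We first prove part~2 for $O=\Omega$. Call a pair of continua $(U,V)$ \emph{unlinked} if there are continua $U_k\to U$ and $V_k\to V$ such that no orbit segment of length at most $k$ goes from $U_k$ to~$V_k$. By a diagonal argument, the unlinked pairs form a closed set. If $(U,V)$ is unlinked, so is $(\Phi^tU,V)$ for each $t\ge0$. Suppose, for a contradiction, that $U$ is unstable, $V$ is stable, both are nondegenerate, and $(U,V)$ is unlinked.

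\step{Step 1} \emph{We may assume that $U$ and $V$ are full and contain $z$.}
Let $\Gamma$ be the union of the full unstable continua $U'$ such that $(U',V)$ is unlinked. By Lemma~\ref{l:full}, $\Gamma$ is closed. We show that it contains $\Phi^tU$ for each $t\ge0$ with $\size(\Phi^tU)>\eps$.

Choose $t_0\ge0$ such that $\diam\Phi^{-s}U<\eps$ for $s\ge t_0$. The function
$$\Theta(Y):=\max_{-t_0\le s\le t}\diam\Phi^sY$$
is continuous on the space of all continua, and $\Theta(U)>\eps$. Given $y\in U$, take $y_k\in U_k$ converging to~$y$. For large $k$, an order arc provides a continuum $U_k'\subset U_k$ containing $y_k$ with $\Theta(U_k')=\eps$. Let $U'$ be a limit point of these continua. Then $y\in U'\subset U$, the continuum $\Phi^tU'$ is full, and $(\Phi^tU',V)$ is unlinked. So $\Phi^ty\in\Gamma$.

By Lemmas~\ref{l:full} and~\ref{l:dense} we conclude that $\Gamma=\Omega$. So we can replace $U$ by a full unstable continuum containing~$z$. Reversing time, we then do the same for~$V$.

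\step{Step 2} \emph{The contradiction.}
By the choice of $\eps$, the sets $W^u:=\pr(U)$ and $W^s:=\pr(V)$ are nondegenerate arcs of the local unstable and stable manifolds of~$z$. Let $n$ and $p$ be given by (B6). The map $T^n$ is a diffeomorphism near $p$, and it sends $W^u$ to a curve transverse to~$W^s$. Choose a small curvilinear square around $T^np$ that has these two curves as its horizontal and vertical midlines.

For large $k$, the continuum $\pr(V_k)$ lies in a thin neighborhood of the arc $W^s$ and has points near both of its ends. So it contains a subcontinuum that crosses the square from top to bottom. Likewise, $\pr(U_k)$ contains a subcontinuum near $p$ whose image under $T^n$ crosses the square from left to right. Two such continua intersect. Hence, for all large $k$, an orbit segment of length at most $(n+1)\tmax$ goes from $U_k$ to~$V_k$. This is the desired contradiction.

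\step{Step 3} \emph{General open sets.}
Let $U$, $V$, $U_k$, $V_k$ and $O$ be as in the statement. By Lemma~\ref{l:dense} there are $y\in U$ and $t\ge0$ with $\Phi^ty\in O$. Take $y_k\in U_k$ converging to $y$, and continua $U'_k\subset U_k$ containing $y_k$, all of the same small positive diameter. Then $\Phi^tU_k'\subset O$ for large~$k$. Along a subsequence, $\Phi^tU_k'$ converges to a nondegenerate unstable continuum. The case already proved, applied to $\Phi^tU_k'$ and $V_k$, completes the proof. \qed

\subsection{Proof of Proposition~\ref{p:gluing}}\label{ss:gluing}
Suppose that for each $k$ the statement with $N=k$ fails for a pair of words $v_k,w_k$. By (B1) there is an arc $\gamma_k\subset M^{v_k}$ of diameter at least $\rho/2$. Put $n_k:=\lfloor(|v_k|-1)/2\rfloor$. By (B2),
$$\diam T^{-i}\gamma_k\le C\Lambda^{-i}\qquad\text{for }0\le i\le n_k .$$
The length of a flight is a Lipschitz function of its endpoints. So, enlarging $C$, the time $t_{k,i}(p)$ that the flow takes from $T^{-n_k}p$ to $T^{-i}p$ varies by at most $C\Lambda^{-i}$ as $p$ runs through~$\gamma_k$. Fix $p_k\in\gamma_k$ and consider the continuum
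$$U_k:=\Phi^{t_{k,0}(p_k)}\big(T^{-n_k}\gamma_k\big).$$
It is obtained by moving each point of $\gamma_k$ along the flow by a time in $[-C,C]$.

Flow $U_k$ backward until $p_k$ reaches $T^{-i}p_k$, which takes a time between $i\tmin$ and $i\tmax$. The resulting set consists of points $\Phi^sT^{-i}p$ with $p\in\gamma_k$ and $|s|\le C\Lambda^{-i}$. By uniform continuity of the flow, there is thus a function $\omega'$ tending to $0$ at $+\infty$, independent of $k$, such that $\diam\Phi^{-t}U_k\le\omega'(t)$ for $0\le t\le n_k\tmin$.

Pass to a subsequence along which $U_k\to U$ and $\gamma_k\to\gamma$. Since $n_k\to\infty$, the continuum $U$ is unstable. It is nondegenerate, for otherwise the nondegenerate continuum $\gamma\subset M$ would lie in an orbit segment, which has only finitely many collisions. In the same way, arcs in $M_{w_k}$ give continua $V_k$ converging to a nondegenerate stable continuum~$V$.

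Put $b:=C+(|a|+2)\tmax$. Apply Proposition~\ref{p:connecting} to $\Phi^bU_k$, $\Phi^{-b}V_k$ and the open set $O:=\pr^{-1}(M_a)$. For infinitely many $k$ we get an orbit segment of bounded length that starts in $M^{v_k}$, passes through $M_a$, and ends in~$M_{w_k}$. By the choice of $b$, these three visits are more than $(|a|+1)\tmax$ apart in time. The three sets are open subsets of $M\setminus\cS_0$ and the flow is continuous, so we can perturb the segment to make its initial point regular. The itinerary of that point contains a word $v_ku_kw_k$, where $u_k$ contains $a$ and has bounded length. For large $k$ this contradicts the choice of $v_k$ and~$w_k$. \qed

\end{document}
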